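\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Wtr}{Wtr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tate}{Tate}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\sQ}{\mathsf{Q}}
\numberwithin{equation}{section}

\begin{document}
\title{Modular invariance in characteristic $p$ and $p$-adic modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

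\begin{abstract}
We prove an analogue of Zhu's modular invariance theorem for holomorphic vertex algebras over $\overline{\mathbf F}_p$, $p\geq 5$, without assuming that they lift to characteristic zero. Such an algebra has a central charge $c\in 4\ZZ$, and its $1$-point functions are modular forms mod $p$. Its character has integer coefficients, and after multiplication by $\eta^c$ it is a Serre $p$-adic modular form of weight $c/2$. The proof combines a trace valued in Witt vectors with the twist fields of a permutation orbifold.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Zhu's theorem \cite{Zhu} says that the $1$-point functions of a holomorphic vertex operator algebra over $\mathbf C$ are modular forms. Franc and Mason \cite{FM} asked how far this connection extends to the $p$-adic modular forms of Serre and Katz. In their work and its sequels \cite{BF,FM2} one completes an algebra of characteristic zero, and $p$-adic modular forms appear as limits of functions whose modularity is known beforehand. Here we show that $p$-adic modular forms also arise with no characteristic zero algebra in sight: they are the characters of holomorphic vertex algebras of characteristic $p$.

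Vertex algebras over finite fields came to prominence through modular moonshine \cite{Ryba,BR}. They now have a theory of Zhu algebras \cite{DR,Gr1} and many examples \cite{LM,GL}. The closest precursor of our work is that of Griffin \cite{Gr2}, who constructs sheaves of coinvariants in any characteristic, proves coherence and factorization, and lists local freeness and the link with modular forms as open directions. As far as we know, no analogue of Zhu's theorem has been available. The characters known to be modular were either computed explicitly or expressed through traces in characteristic zero.

There are three obstacles. First, the differential equations used by Zhu determine a series in characteristic $p$ only up to a power series in $q^p$. Second, traces see the dimensions of the graded pieces only modulo $p$. Third, the literal analogue of Zhu's theorem is false: the simple Heisenberg algebra in characteristic $p$ is holomorphic, but its character has level $p^2$.

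Section \ref{s:primer} reviews conformal blocks. In Section \ref{s:twist} we construct twist fields and use them to define the central charge. Section \ref{s:witt} introduces correlation functions with values in Witt vectors, and Section \ref{s:heis} treats the Heisenberg algebra. Section \ref{s:proof} proves the following result. Our use of the word \emph{holomorphic} includes $C_2$-cofiniteness, self-duality and an action of coordinate changes; see Definition \ref{d:hol}.

\begin{thm}\label{main}
Let $p\geq5$ and let $V=\bigoplus V_n$ be a holomorphic vertex algebra over $k=\overline{\mathbf F}_p$. There is an integer $c\geq0$, divisible by $4$, with the following properties.
\begin{enumerate}
\item[(a)] For $v\in V_n$, the normalized $1$-point function $\eta^cZ[v]$ is a modular form over $k$ of level one and weight $n+c/2$.
\item[(b)] Let $\chi=\sum_n(\dim V_n)q^{n-c/24}$. Then $\eta^c\chi\in\ZZ[\![q]\!]$ is a Serre $p$-adic modular form of weight $c/2$.
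\end{enumerate}
\end{thm}

Part (a) is Zhu's theorem mod $p$; for example, $c=24$ forces $\chi\equiv j+\text{constant}\pmod p$. Part (b) says that an object defined only modulo $p$ imposes modularity modulo every power of $p$.

To see dimensions exactly, we replace the trace by the Witt vector of the Fredholm determinant. This is not additive, but the failure is measured by correlation functions on \'etale covers of $p$-power degree. Those covers remain \'etale precisely over the ordinary locus, which is why $p$-adic modular forms occur. The Ward identities then control each Witt component up to one scalar $\beta(E)$ for each elliptic curve $E$. To fix this scalar we use the $2$-point function of a twist field of $V\otimes V$. It is an elliptic function whose four poles see the four \'etale double covers of $E$, and it gives $\beta(X)=2\beta(E)$ for each connected double cover $X$. Since $E$ is also a double cover of $X$, we get $\beta=0$.

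Several ingredients are borrowed. The Witt trace is due to Almkvist \cite{Alm} and its addition formula to Amitsur \cite{Ami}; see also \cite{DKNP}. The twisted sector is that of Barron, Dong and Mason \cite{BDM}. Locality is proved by differential equations, as in Huang \cite{Hu2}, but with divided powers. Over $\mathbf C$, the relation between permutation orbifolds and Hecke operators is discussed by Tuite \cite{Tuite}.

\subsection{Notation and terminology}
\begin{enumerate}
\item[---] Throughout, $p\geq5$ and $k=\overline{\mathbf F}_p$.
\item[---] $W(B)$ is the ring of $p$-typical Witt vectors of $B$, with components numbered from $0$, Teichm\"uller map $[\,\cdot\,]$ and Verschiebung $\Ver$.
\item[---] $\eta,\Delta,E_\kappa,j$ denote the usual $q$-series. A modular form over $k$ is a homogeneous element of the polynomial ring $k[E_4,E_6]$.
\item[---] A Serre form of weight $\kappa$ is a uniform $p$-adic limit of modular forms of level one whose weights tend to $\kappa$ in $\ZZ_p\times\ZZ/(p-1)$ \cite{Se2}.
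\item[---] $Z(v)=\Tr_Vo(v)q^{L(0)-c/24}$, where $o(v)$ is the zero mode. Let $\rho_q$ express the coordinate $x-1$ on $\Tate(q)=\mathbf G_m/q^{\ZZ}$ in terms of the Weierstrass coordinate $-X/Y$ of the short model attached to $dx/x$. With $R$ as in Definition \ref{d:hol}, put $Z[v]=Z(R(\rho_q)v)$. This replaces Zhu's square bracket grading, and it equals $Z(v)$ for primary $v$.
\end{enumerate}

\section{Primer on conformal blocks in characteristic $p$}\label{s:primer}
\subsection{Holomorphic vertex algebras}
Let $V=\bigoplus_{n\geq0}V_n$ be a graded vertex algebra over $k$, with $V_0=k\bone$ and $\dim V_n<\infty$. The operator $\lambda^{L(0)}$ is $\lambda^n$ on $V_n$. Let $\Aut\mathcal O$ be the group scheme of series $\rho=a_1t+a_2t^2+\cdots$ with $a_1$ invertible, and put $\rho_z(t)=\rho(z+t)-\rho(z)$.

\begin{dfn}\label{d:hol}
We call $V$ \emph{holomorphic} if the following hold.
\begin{enumerate}
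\item (Coordinate changes) There is an algebraic representation $R$ of $\Aut\mathcal O$ on $V$ that fixes $\bone$, with $R(\lambda t)=\lambda^{L(0)}$ and
\[R(\rho)Y(a,z)R(\rho)^{-1}=Y(R(\rho_z)a,\rho(z)).\]
\item (Self-duality) There is a nondegenerate symmetric form, for which the $V_n$ are orthogonal and $(\bone,\bone)=1$, such that
\[(Y(a,z)b,b')=(b,Y(R(\iota_z)a,z^{-1})b'),\qquad \iota_z(t)=(z+t)^{-1}-z^{-1}.\]
\item ($C_2$-cofiniteness) The vectors $a(-m)b$, $m\geq2$, span a subspace of finite codimension.
\item (Trivial Zhu algebra) $V=k\bone+O(V)$, where $O(V)$ is spanned by the vectors $\Res_z z^{-m}Y((1+z)^{L(0)}a,z)b$ with $m\geq2$.
\end{enumerate}
\end{dfn}

Over $\mathbf C$, axiom (1) is Huang's formula \cite{Hu1} and is automatic. In characteristic $p$ it supplies divided powers of the Virasoro operators, and an action of $\Aut\mathcal O$ is also assumed in \cite{Gr2}. Axiom (4) holds if $V$ is rational and is its own only simple module \cite{DR}. The axioms are preserved by tensor products. From now on $V$ is holomorphic.

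\subsection{Coinvariants}
We follow \cite{FBZ,Gr2}. Let $X$ be a smooth projective curve with geometrically connected fibres over a $k$-algebra $B$, and let $S$ be a nonempty finite set of disjoint sections. Axiom (1) gives a bundle $\cV$ on $X$: a vector written as $v$ in a coordinate $t$ is written as $R(\rho)v$ in the coordinate $\rho(t)$. A section $s$ of $\cV$ on the punctured disc at $P$ defines a field $Y_P(s)$ on $\cV_P$, independent of the coordinate. The \emph{coinvariants} $\cC(X,S)$ are the quotient of $\bigotimes_{P\in S}\cV_P$ by the Ward relations
\[\sum_{P\in S}\Res_PY_P(s)v,\qquad s\in\Gamma(X\setminus S,\cV\otimes\Omega^1).\]
Their formation commutes with base change. A \emph{block} is a $B$-linear map on $\cC(X,S)$. On an elliptic curve, translating a formal coordinate at the origin trivializes $\cV$. The constant sections are then the translation invariant ones.

\begin{lem}\label{l:blocks}
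\begin{enumerate}
\item[(a)] Inserting $\bone$ at a new point $P$ gives a surjection $\cC(X,S)\to\cC(X,S\cup\{P\})$.
\item[(b)] $\cC(\mathbf P^1,S)$ is free of rank one, generated by the vacuum.
\item[(c)] If $X$ is an elliptic curve in Weierstrass form, then $\cC(X,S)$ is finitely generated.
\item[(d)] If moreover $B$ is a field and $j(X)$ is transcendental over $k$, then $\cC(X,S)$ is spanned by the vacuum.
\end{enumerate}
\end{lem}
\begin{proof}
(a) As $X\setminus S$ is affine, it carries a section with polar part $a\,dt/t$ at $P$ and no other pole. Its Ward relation replaces $a$ by $\bone$ at $P$.

(b) For $a\in V_n$ with $n>0$, the section $a\,dx/x$ is regular at infinity. So $a=a(-1)\bone$ vanishes in $\cC(\mathbf P^1,\{0\})$, and by (a) the vacuum generates for every $S$. The rational functions $(v_\infty,Y(v_1,x_1)\cdots Y(v_l,x_l)\bone)$ form a block with value $1$ on the vacuum, by the Jacobi identity and axiom (2). We call it the \emph{normalized} block.

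(c) By (a) and translation we may take $S=\{0\}$. Let $\omega$ be an invariant differential. For $m\geq2$ there is a function $f=t^{-m}+\cdots$ regular away from $0$. For invariant $a$, the relation given by $af\omega$ is, up to a unit, $a(-m)b$ plus terms of lower weight. Now use axiom (3).

(d) It suffices to treat $\Tate(q)$ with $S=\{0\}$. The relations are defined over $k[\![q]\!]$, and the quotient of $V\otimes k[\![q]\!]$ is finitely generated as in (c). In the coordinate $t=x-1$ we have $\omega=dt/(1+t)$, and an invariant section has the field $Y((1+t)^{L(0)}a,t)$. At $q=0$ the functions $f$ include $(1+t)t^{-m}$ for $m\geq2$, so the relations include $O(V)$. Axiom (4) and Nakayama's lemma finish the proof.
\end{proof}

\section{Twist fields}\label{s:twist}
\subsection{Double covers and stratifications}
Put $H_0=V\otimes V$ and $H_1=V$. On a double cover of the $x$-line, $x$ trivializes $\cV$ away from infinity and the branch points, so each $a\in V$ defines a section. The fibres at the two points above an unramified value of $x$, once ordered, have tensor product $H_0$. At a branch point $x=z$, the coordinate $y=\sqrt{x-z}$ identifies the fibre with $H_1$, and $a$ acts by
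\[a^{\tw}(y)=Y\bigl(R(\sqrt{y^2+t}-y)a,\,y\bigr).\]
The deck transformation acts by an involution $\theta$, which is the transposition on $H_0$ and $(-1)^{L(0)}$ on $H_1$. Its fixed space $H_\delta^+$ is identified with a subspace of the fibre without any choices. Other vectors are regarded as elements of the fibre itself.

Above infinity we use the coordinate $x^{-1}$ or $x^{-1/2}$. The invariant form then turns a block into a map with values in the algebraic completion $\overline H_\delta$. For instance, the normalized block on $\zeta^2=x^\delta$, with $u\in H_0$ inserted above $x=\xi^2$, is a map $Y_\delta(u,\xi)\colon H_\delta\to\overline H_\delta$. Explicitly,
\[Y_0(a\otimes b,\xi)=Y(a,\xi^2)\otimes Y(b,\xi^2),\qquad Y_1(a\otimes b,\xi)=a^{\tw}(\xi)b^{\tw}(-\xi),\]
the latter by rational continuation.

Let $D(\epsilon)$ be the transpose of $R(t(1-\epsilon t^2)^{-1/2})$. It is a formal one-parameter group on $H_1$ commuting with $\theta$. Changing the coordinate at infinity from $1/\zeta$ to $x^{-1/2}$ shows that $w\mapsto D(z)w$ is the normalized block on $\zeta^2=x-z$. Hence
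\begin{equation}\label{e:D}
a^{\tw}(y)D(\epsilon)=D(\epsilon)a^{\tw}(\sqrt{y^2-\epsilon}).
\end{equation}
Moving a branch point by a nilpotent $\epsilon$ does not change the cover away from the marked points. So by \eqref{e:D}, inserting $D(\epsilon)$ at a branch point carries blocks for the position $z$ to blocks for $z+\epsilon$. If the base $B$ is \'etale over the space of positions of the moving branch points, the coinvariants thus acquire a \emph{stratification}, that is, an action of all divided power differential operators. A block is \emph{horizontal} if inserting $D(\epsilon)$ has the same effect as the Taylor expansion $z\mapsto z+\epsilon$.

We use two standard facts about a stratified module $M$ over a smooth $k$-algebra $B$.
\begin{enumerate}
\item[(S1)] If $M$ is finitely generated, it is projective \cite[2.16]{BO}.
\item[(S2)] Suppose that $M=Be$ is free of rank one and that $B^\times/k^\times$ has basis $f_1,\dots,f_l$. Then $e\mapsto\prod f_i^{b_i}$ is horizontal for unique $b_i\in\ZZ_p$.
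\end{enumerate}
Here $f^b$ is a symbol whose Taylor expansion is the binomial series. Fact (S2) follows from Katz's theorem \cite[Theorem 1.3]{Gie} that a stratification is a compatible system of Frobenius descents. Indeed, the $n$th descent is generated by $e/g_n$ for a unit $g_n$ that is unique up to $p^n$th powers, and $b_i$ is the limit of the exponents of $g_n$. The classes of the $b_i$ in $\ZZ_p/\ZZ$ do not depend on $e$. A horizontal block with values in Laurent series, multiplied by such symbols, is a constant multiple of the one in (S2).

\subsection{The central charge}
Consider $\zeta^2=(x-z_1)(x-z_2)$, marked at the branch points and above infinity. By Lemma \ref{l:blocks}(b) and (S2), there is a unique $h\in\ZZ_p$ such that $(z_1-z_2)^{-2h}$ times the normalized block is horizontal. We denote this horizontal block by $\Sigma_{z_1,z_2}(w_1,w_2)\in\overline H_0$. Uniqueness of the normalized block under translation and scaling gives
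\begin{equation}\label{e:Sigma}
\Sigma_{z_1,z_2}=Y(\Sigma_{z_1-z_2,0},z_2)\bone,\qquad \Sigma_{z,0}(\bone,\bone)=z^{-2h}(\bone+O(z)).
\end{equation}
More generally, $z^{2h}\Sigma_{z,0}(w_1,w_2)\in H_0^+(\!(z)\!)$ for $w_i\in H_1^+$.

\begin{dfn}
The \emph{central charge} of $V$ is $c=16h$.
\end{dfn}
Over $\mathbf C$ one has $D(\epsilon)=\exp(\epsilon L(-2)/2)$, and $c/16$ is the familiar weight of a twist field.

Next let $z=\xi^2$ and consider $\zeta^2=x^\delta(x-z)$. Fix the orderings and square roots above $0$ and $\infty$ by $\zeta\sim\sqrt{-1}\,\xi x^{\delta/2}$ and $\zeta\sim x^{(\delta+1)/2}$. The \emph{twist field}
\[\sigma(w,\xi)\colon H_\delta\to\overline H_{1-\delta}\]
is $z^{-2h\delta}$ times the normalized block, with $w$ inserted at $x=z$. It is horizontal. For $\delta=1$ it is $\Sigma_{z,0}(w,\cdot)$, and for $\delta=0$ horizontality can be tested on the vacuum, where $\sigma(w,\xi)\bone=D(z)w$.

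For $w\in H_1^+$ we have $\sigma(w,-\xi)=\theta\sigma(w,\xi)=\sigma(w,\xi)\theta$. Give $H_0$ its usual grading and $H_1$ the grading $h+L(0)/2$. By scaling,
\begin{equation}\label{e:hom}
\text{the entries of $\sigma(\bone,\xi)$ from degree $m$ to degree $n$ lie in } k\,\xi^{2(n-m-h)}.
\end{equation}

\subsection{Locality}
Let $z_i=\xi_i^2$ and $B=k[\xi_1^{\pm1},\xi_2^{\pm1},(z_1-z_2)^{-1}]$. Consider the family
\[C_\delta\colon\quad\zeta^2=x^\delta(x-z_1)(x-z_2),\]
marked above $0,z_1,z_2,\infty$, with $\zeta\sim-\xi_1\xi_2x^{\delta/2}$ at $0$ and $\zeta\sim x^{1+\delta/2}$ at $\infty$. Let $M_\delta$ be its module of coinvariants. Note that $C_1$ is an elliptic curve marked at its $2$-torsion points.

\begin{prop}\label{p:local}
\begin{enumerate}
\item[(a)] $M_\delta$ is free of rank one, and $8h\in\ZZ$.
\item[(b)] Suppose $h\in\ZZ$ and $w_1,w_2\in H_1^+$. The entries of $\sigma(w_1,\xi_1)\sigma(w_2,\xi_2)$ on $H_\delta$ are expansions of elements of $B$. The same elements represent the product in the opposite order. Their expansion at $\xi_1=\xi_2$ is
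\[\lambda_\delta\,Y_\delta\bigl(\Sigma_{z_1-z_2,0}(w_1,w_2),\xi_2\bigr),\]
where $\lambda_\delta\in k^\times$ depends only on $V$ and $\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Pi$ be the product and $\Pi'$ the iterate $Y_\delta(\Sigma_{z_1-z_2,0},\xi_2)$, viewed as formal series. Both are blocks for $C_\delta$, by the usual sewing argument. Take a section $af\,dx$ regular away from the marked points. Expanding $f$ in powers of $z_2/x$ gives sections on the curve of the left factor of $\Pi$. Expanding in powers of $x/z_1$ gives sections on the curve of the right factor. The two expansions agree in the region $z_2\ll x\ll z_1$. When the two Ward relations are added, the residues on the intermediate space cancel, and the relation for $C_\delta$ remains. All sums converge $\xi_2$-adically. For $\Pi'$, expand in powers of $(z_1-z_2)/(x-z_2)$ and of $(x-z_2)/z_2$.

Both blocks are nonzero, as their leading terms on vacua show. The product is horizontal because each factor is. The iterate is horizontal by \eqref{e:Sigma} and the translation covariance of $Y_\delta$.

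The module $M_0$ is free of rank one by Lemma \ref{l:blocks}(b). By parts (c) and (d) of that lemma and (S1), $M_1$ is projective of rank at most one. It is nonzero and $B$ is factorial, so it too is free of rank one.

Let $b_1,b_2,b_\pm\in\ZZ_p/\ZZ$ be the exponents in (S2) of $\xi_1,\xi_2,\xi_1\pm\xi_2$. The family is symmetric in $\xi_1,\xi_2$, and $\xi_1\mapsto-\xi_1$ changes only the labelling above $0$. So $b_1=b_2$ and $b_+=b_-$. The block $\Pi'$ shows that $b_-=-2h$. For $\delta=1$, the block $\Pi$ has values in $z_2^{-2h}k[\xi_1^{\pm1}](\!(\xi_2)\!)$. Hence $b_2=-4h$ and $b_1+b_++b_-=0$, which gives $8h\in\ZZ$. For $\delta=0$, the block $\Pi$ gives $b_2=0$.

If $h\in\ZZ$, all the exponents vanish. Then $M_\delta$ has a $B$-valued horizontal block, and $\Pi$, $\Pi'$ and the opposite product are constant multiples of it. On vacua, $\Pi=(z_1-z_2)^{-2h}(\lambda_\delta+O(\xi_1-\xi_2))$. Since $2h$ is even, the two products have the same leading term, so they agree.
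\end{proof}

These constructions commute with tensor products. In particular $h$ is additive and $\lambda_\delta$ is multiplicative.

\subsection{Two properties of the operator product}
\begin{lem}\label{l:span}
The coefficients of the series $\Sigma_{z,0}(\bone,w)$, $w\in H_1^+$, span $H_0^+$.
\end{lem}
\begin{proof}
Let $U$ be the span obtained by allowing all $w\in H_1$, and let $a\in V$. For large $m$, the sections $a\,x^i(x-z)^mdx$ and $a\,x^i(x-z)^m\zeta\,dx$ act by zero on the vacuum at $z$. Their Ward relations show that their action above infinity takes $\Sigma_{z,0}(\bone,w)$ to a series with coefficients in $U$. Inverting $(x-z)^m$ and $(x-z)^m\zeta$ as series in $z/x$, we find that all operators $a(n)\otimes1\pm1\otimes a(n)$ preserve $U$. As $\bone\in U$, we get $U=H_0$. Now take $\theta$-invariants.
\end{proof}

\begin{lem}\label{l:cov}
Suppose $h\in\ZZ$. Let $\rho$ be a point of $\Aut\mathcal O$ over an algebraically closed field $K\supseteq k$, and put $\tilde\rho(y)=\sqrt{\rho(y^2)}$. For $w\in H_1^+$,
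\[R(\rho)^{\otimes2}\,\Sigma_{z,0}(\bone,w)=\rho'(z)^h\rho'(0)^h\,\Sigma_{\rho(z),0}(\bone,R(\tilde\rho)w).\]
\end{lem}
\begin{proof}
Let $z_1,z_2$ be formal variables. Construct $\Sigma$ in the coordinate $\rho(x)$ and transport it back to the coordinate $x$; call the result $\Sigma'$. The Ward relations extend to sections on the double cover of the formal disc, since the sums converge $(z_1,z_2)$-adically. In that form they are independent of the coordinate. So $\Sigma'$ is a block, and $\Sigma'=\alpha(z_1,z_2)\Sigma$ by Lemma \ref{l:blocks}(b). Evaluating on vacua with \eqref{e:Sigma}, we see that $\alpha$ is a symmetric power series with $\alpha(z,z)=\rho'(z)^{-2h}$.

For $\Sigma'$, the motion $z_1\mapsto z_1+\epsilon$ is implemented by the transported operator $D'(\epsilon)$. This operator does not involve $z_2$, and it satisfies \eqref{e:D}. Thus $D(\epsilon)^{-1}D'(\epsilon)$ commutes with all fields. It therefore defines a block on $(\mathbf P^1,\{0,\infty\})$, so it is a scalar. Hence $\alpha(z_1+\epsilon,z_2)/\alpha(z_1,z_2)$ is independent of $z_2$. By symmetry $\alpha=g(z_1)g(z_2)$ for some series $g$, and the diagonal gives $\alpha=\rho'(z_1)^{-h}\rho'(z_2)^{-h}$.
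\end{proof}

Let $E$ be an elliptic curve over $K$ and $t$ a formal coordinate at its origin. Let $\omega$ be the invariant differential equal to $dt$ there. By Lemma \ref{l:cov}, the space
\begin{equation}\label{e:S}
\mathcal S(E)=\bigl\{(dt/\omega)^h\,\Sigma_{t,0}(\bone,w):w\in H_1^+\otimes K\bigr\}
\end{equation}
of Laurent series with coefficients in $\cV_0\otimes\cV_0$ does not depend on $t$.

\section{Witt traces}\label{s:witt}
\subsection{The Witt trace}
For a square matrix $A$ write $\det(1-sA)=\prod_{m\geq1}(1-a_ms^m)$, and put
\[\Wtr(A)=(a_1,a_p,a_{p^2},\dots).\]
The ghost components of this Witt vector are $\Tr A^{p^n}$. Comparing ghost components for generic matrices over $\ZZ$ proves that $\Wtr(AB)=\Wtr(BA)$, that $\Wtr(\lambda A)=[\lambda]\Wtr(A)$, and that
\begin{gather}
\Wtr(A\otimes B)=\Wtr(A)\Wtr(B),\qquad\Wtr(\theta(A\otimes B))=\Wtr(AB),\label{e:tensor}\\
\Wtr\Bigl(\sum_iA_i\Bigr)=\sum_{r\geq0}\Ver^r\sum_{\mathbf i}\Wtr(A_{i_1}\cdots A_{i_{p^r}}).\label{e:amitsur}
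\end{gather}
In \eqref{e:tensor}, $\theta$ is the transposition and we use that $p$ is odd. In Amitsur's formula \eqref{e:amitsur}, $\mathbf i$ runs over the aperiodic cyclic words of length $p^r$.

From now on $K$ is the completion of an algebraic closure of $k(\!(q)\!)$. Suppose an infinite matrix over $K$ has entries $O(\mu^m\nu^n)$ from degree $m$ to degree $n$, with $\mu\nu<1$. It is then a completely continuous operator on a suitable Banach space, and we define $\Wtr$ by its Fredholm determinant \cite{Se1}. The identities above pass to the limit when the cyclic products of entries decay geometrically, as they do in every case below.

\subsection{Correlation functions on Tate curves}
Let $E=\Tate(Q)$ with $Q\in K$, $0<|Q|<1$. Trivialize $\cV$ by translating the coordinate $x-1$. A \emph{product state} on a finite set $S\subset E(K)$ is a family $v=(v_1,\dots,v_l)$ of vectors, one at each point. Lift the points to $x_i\in K^\times$ with all $|x_i/x_{i'}|>|Q|$. Let $\mathbf Y(v)$ be the matrix of values of the rational functions given by $\prod_iY(x_i^{L(0)}v_i,x_i)$.

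Apart from a fixed power of $\prod(x_i-x_{i'})$, an entry from degree $m$ to degree $n$ is a Laurent polynomial over $k$ of total degree $n-m+O(1)$. By locality, its degree in any subset of the variables is at least $-m-O(1)$. So the entry is $O(\max|x_i|^n\min|x_i|^{-m})$, and we may define
\[\Phi_E(v)=\Wtr\bigl(\mathbf Y(v)Q^{L(0)-c/24}\bigr)\in W(K).\]
Write $\phi_E$ for the $0$th component, which is the ordinary trace. On the vacuum of $\Tate(q)$, the value of $\Phi$ is the series $\chi$ with $[q]$ substituted for $q$.

By cyclicity, $\Phi_E(v)$ does not depend on the lifts. It is unchanged by inserting vacua, by translation (conjugate the matrix) and by inversion (transpose it). So when $24\mid c$ it depends only on $E$ and $v$. For the rest of this section we assume $h\in3\ZZ$, so that $48\mid c$. We put $\Phi_{E\sqcup E}(v,v')=\Phi_E(v)\Phi_E(v')$.

Let $E^{(r)}\to E$ be the cover $\Tate(Q^{p^r})\to\Tate(Q)$. Intrinsically, it is the \'etale isogeny of degree $p^r$. Let $X\to E$ be the identity or an \'etale double cover, and put $X^{(r)}=X\times_EE^{(r)}$. Consider $u=\sum\lambda_iu_i$, where the $u_i$ are product states on $X$ that differ only above one point $P\in E$. For a double cover we allow insertions only above $P=0$. A function $\mathbf i$ from the fibre of $E^{(r)}$ over $P$ to the index set determines a product state $u_{\mathbf i}$ on $X^{(r)}$ by pullback, and a product $\lambda_{\mathbf i}$ of coefficients. Define
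\begin{equation}\label{e:sum}
\Phi_X(u)=\sum_{r\geq0}\Ver^r\sum_{\mathbf i}[\lambda_{\mathbf i}]\,\Phi_{X^{(r)}}(u_{\mathbf i}),
\end{equation}
where $\mathbf i$ runs over the free orbits of the Galois group of $E^{(r)}/E$. We allow Laurent series $u$, in which case the $\lambda_i\in K(\!(t)\!)$ tend to $0$.

Formula \eqref{e:sum} is Amitsur's formula for a single Witt trace, so it does not depend on the decomposition of $u$. For $X=E$, move the powers of $Q^{L(0)}$ to the right in each word of \eqref{e:amitsur}. This recovers $\Wtr(\mathbf Y(u)Q^{L(0)-c/24})$. For double covers, let $\sQ$ be $Q^{L(0)-c/12}$ on $H_0$ and $(Q^{1/2})^{L(0)-c/24}$ on $H_1$. The same manipulation, together with \eqref{e:tensor}, shows that $\Phi_X(u)$ is the Witt trace of the following operator:
\begin{equation}\label{e:table}
\begin{array}{c|cccc}
X&E\sqcup E&\Tate(Q^2)&\Tate(Q^{1/2})&\Tate(-Q^{1/2})\\\hline
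\text{operator}&Y_0(u,1)\sQ&\theta Y_0(u,1)\sQ&Y_1(u,1)\sQ&\theta Y_1(u,1)\sQ
\end{array}
\end{equation}
In the second column, for example, a word of odd length $m$ puts the two halves of each $u_i$ at points of $\Tate(Q^{2m})$ that differ by $Q^m$. This is a fibre over $\Tate(Q^m)$, as required.

\begin{lem}\label{l:ward}
Let $v$ be a product state on $S$. Let $s=fa$, with $a$ an invariant section of $\cV$ and $f$ regular on $E\setminus S$. Then $P\mapsto\Phi_E(s(P),v)$ is a Witt vector of regular functions on $E\setminus S$. Its Laurent expansion at $P\in S$, in any coordinate, is $\Phi_E(Y_P(s)v)$. In particular, $\phi_E$ is a nonzero block.
\end{lem}
\begin{proof}
As $f$ contributes a factor $[f]$, we may take $f=1$. The bounds above are locally uniform in the position $x$ of the new point. So each coefficient of the Fredholm determinant is meromorphic on $|Q|\max|x_i|<|x|<|Q|^{-1}\min|x_i|$, with poles only above $S$. Cyclicity gives invariance under $x\mapsto Qx$, so each component is a rational function on $E$. The expansion follows from the associativity of vertex operators and \eqref{e:amitsur}. The last claim is the residue theorem for the $0$th component.
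\end{proof}

\subsection{The $2$-point function of a twist field}
For $0\neq P\in E[2]$, let $X_P\to E$ be the isogeny dual to $E\to E/\langle P\rangle$. Put $X_0=E\sqcup E$.

\begin{prop}\label{p:F}
Suppose $h\in3\ZZ$ and $\lambda_0=\lambda_1=1$. For each $\Sigma\in\mathcal S(E)$ there is a Witt vector $F$ of regular functions on $E\setminus E[2]$ whose expansion at each $P\in E[2]$ is the pullback of $\Phi_{X_P}(\Sigma)$ under multiplication by $2$.
\end{prop}
\begin{proof}
Take $t=x-1$, so that $\Sigma=x^h\Sigma_{x-1,0}(\bone,w)$. Put $x=y^2$ and $\sigma[y]=y^{2h}\sigma(\bone,y)$. In the grading of \eqref{e:hom}, $\sQ$ acts in degree $n$ by $Q^{n-c/12}$ on both $H_0$ and $H_1$, because $h=c/16$. Hence $\sQ\sigma[y]=\sigma[Q^{1/2}y]\sQ$.

Let $A_\delta(y)$ be the matrix of rational functions representing $\sigma[y]\sigma(w,1)$ on $H_\delta$. By Proposition \ref{p:local}, its entries become Laurent polynomials after multiplication by a fixed power of $y^2-1$. Apply \eqref{e:hom} to the two orders of the product. It shows that, from degree $m$ to degree $n$, the exponents lie between $-2m-O(1)$ and $2n+O(1)$. Therefore
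\[F_\delta(y)=\Wtr(A_\delta(y)\sQ)\]
is meromorphic on $|Q|^{1/2}<|y|<|Q|^{-1/2}$, with poles only at $\pm1$. For $1<|y|<|Q|^{-1/2}$, cyclicity and locality give
\[F_\delta(y)=\Wtr\bigl(\sigma(w,1)\sQ\sigma[y]\bigr)=\Wtr\bigl(\sigma(w,1)\sigma[Q^{1/2}y]\sQ\bigr)=F_{1-\delta}(Q^{1/2}y).\]
So $F_0$ continues to a $Q$-periodic function $F$, with poles only at $\pm1$ and $\pm Q^{1/2}$. By Proposition \ref{p:local}, $A_\delta(y)$ has the expansion $Y_\delta(\Sigma,1)$ at $y=1$. As $A_\delta(-y)=\theta A_\delta(y)$, it has the expansion $\theta Y_\delta(\Sigma,1)$ at $y=-1$. Now compare with \eqref{e:table}.
\end{proof}

\section{Proof of modular invariance}\label{s:proof}
We have $8h\in\ZZ$, and the elements of $k^\times$ are roots of unity of order prime to $p$. After replacing $V$ by a tensor power of exponent prime to $p$, we may therefore assume the hypotheses of Proposition \ref{p:F}. We return to the original algebra in Subsection \ref{ss:end}.

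Let $\mathcal E$ be the class of elliptic curves over $K$ isogenous to $\Tate(q)$. All of them are Tate curves with transcendental $j$-invariant. We work in two parallel settings.
\begin{enumerate}
\item[(G)] Let $\tau$ be a field automorphism of $K$, not necessarily continuous, that fixes $k(j)$. It permutes $\mathcal E$. Put $\Phi^\tau_E(v)=\tau^{-1}\Phi_{\tau E}(\tau v)$. Formula \eqref{e:sum}, Lemma \ref{l:ward} and Proposition \ref{p:F} are algebraic statements that do not refer to the uniformization. So they also hold for $\Phi^\tau$. We write $F^\tau$ for the resulting function.
\item[(I)] Let $\oo\supset k[j]$ be a valuation ring of $K$, with multiplicative valuation $\|\cdot\|$. Each $E\in\mathcal E$ extends to an elliptic curve over $\oo$. A product state is \emph{integral} if its points have distinct reductions and its vectors are defined over $\oo$.
\end{enumerate}
In setting (I), let $g$ be a regular function on $E\setminus E[2]$. The largest valuation of a Laurent coefficient of $g$ at $P\in E[2]$, in an integral coordinate, is independent of $P$. This is because the special fibre is reduced and irreducible. We denote it by $\|g\|$. In both settings, $\bar F$ denotes the $0$th component of $F$.

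\subsection{Descent modulo $p$}
\begin{prop}\label{p:modp}
Let $E\in\mathcal E$. In setting (G), $\phi_E^\tau=\beta\phi_E$ with $\beta^3=1$. In setting (I), the maximum of $\|\phi_E(v)\|$ over integral states on any set $S$ with distinct reductions is $1$.
\end{prop}
\begin{proof}
(G) By Lemma \ref{l:blocks}(d), $\phi^\tau_E=\beta(E)\phi_E$ with $\beta(E)\in K^\times$ independent of $S$. By Lemma \ref{l:span} we can choose $\Sigma$ with $\bar F\neq0$. The expansion at $0$ gives $\bar F^\tau=\beta(E)^2\bar F$. The expansion at $P\neq0$ gives $\bar F^\tau=\beta(X_P)\bar F$. So $\beta(X_P)=\beta(E)^2$. As $E$ is also a double cover of $X_P$, we get $\beta(E)^4=\beta(E)$.

(I) By Lemma \ref{l:blocks}(a) and (c), the maximum $m(E)$ exists and is independent of $S$. Use an integral coordinate in \eqref{e:S} and let $w$ run over $H_1^+$. The block $\phi_{X_P}$ is invariant under the deck transformation, so it vanishes on antisymmetric tensors. By Lemma \ref{l:span}, $\max_w\|\bar F\|$ equals $m(E)^2$ when computed at $0$, and $m(X_P)$ when computed at $P\neq0$. As before $m(E)^4=m(E)$, so $m(E)=1$.
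\end{proof}

Replacing $V$ by $V^{\otimes3}$, we may now assume that $\phi^\tau=\phi$.

\subsection{Descent of all Witt components}
\begin{prop}\label{p:witt}
In setting (G), $\Phi^\tau=\Phi$. In setting (I), if $\Tate(q)$ has ordinary reduction over $\oo$, then $\Phi_E(v)\in W(\oo)$ for all $E\in\mathcal E$ and all integral $v$.
\end{prop}
\begin{proof}
In setting (G) put $\oo=K$, $I=0$ and $\Psi=\Phi-\Phi^\tau$, and call every state integral. In setting (I) put $I=\oo$ and $\Psi=\Phi$.

In setting (I), ordinarity has two consequences. First, the covers $E^{(r)}\to E$ are \'etale over $\oo$, so the states $u_{\mathbf i}$ in \eqref{e:sum} are integral if the $u_i$ are. Second, the isomorphisms $\widehat E\cong\widehat{\mathbf G}_m$ form a pro-finite \'etale scheme over $\oo$, the Igusa tower \cite{Katz}. So the Tate coordinate $x-1$ is integral.

We show by induction on $n\geq1$ that the first $n$ components of $\Psi_E(v)$ lie in $I$, for all $E\in\mathcal E$ and integral $v$. The case $n=1$ is Proposition \ref{p:modp}. Assume the claim for $n$. It then also holds for $E\sqcup E$. Let $\psi_X(v)\in K/I$ be the class of the next component, which has index $n$.

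Consider the Witt vectors whose first $n$ components lie in $I$. On this group, the class of the component of index $n$ is additive. Multiplication by $a\in W(\oo)$ multiplies that class by $a_0^{p^n}$. By the induction hypothesis, the terms with $r\geq1$ in \eqref{e:sum} for $\Psi$ have their first $n+1$ components in $I$. It follows that $\psi_X^{1/p^n}$ is $\oo$-multilinear. It also follows that, for integral $u_m$,
\begin{equation}\label{e:comp}
\Psi_X\Bigl(\sum_mu_mt^m\Bigr)_n\equiv\sum_m\psi_X(u_m)\,t^{mp^n}\pmod{I(\!(t)\!)}.
\end{equation}

\emph{Step 1: $\psi_E^{1/p^n}$ is a block.} Apply Lemma \ref{l:ward} to an integral section $s=fa$. Multiply the component of index $n$ by $\omega=dx/x$ and use the residue theorem. At $P\in S$ take the coordinate $t=x/x_P-1$, so that $\omega=dt/(1+t)$. As $p$ is odd,
\[\Res t^{mp^n}\omega=\Res t^m\omega\in\{0,\pm1\}.\]
By \eqref{e:comp}, $\psi_E$ therefore vanishes on $\sum_P\Res_PY_P(s)v\,\omega$. These vectors span the Ward relations over $\oo$.

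\emph{Step 2: $\psi_E=\beta(E)\phi_E^{p^n}$ for some $\beta(E)\in K/I$.} Over $\oo$, the curve $E$ is a member of the family $C_1$. By Proposition \ref{p:local}(a) and Lemma \ref{l:blocks}(a), the $\oo$-module $\cC(E,S)$ is cyclic whenever $S$ contains a coset of $E[2]$. By Proposition \ref{p:modp}, $\phi_E$ takes a unit value on a generator. This proves the claim for such $S$. Any integral state may be enlarged by vacua on a coset in general position, so the claim holds for all $S$, with the same $\beta(E)$.

Since $\Phi_{E\sqcup E}$ is a product and $n\geq1$, we also have $\psi_{X_0}=\beta(X_0)\phi_{X_0}^{p^n}$ with $\beta(X_0)=2\beta(E)$.

\emph{Step 3: $\beta(E)=0$.} Use the Tate coordinate in \eqref{e:S}. Choose $w\in H_1^+$ with $\bar F\neq0$ in setting (G), or with $\|\bar F\|=1$ in setting (I). Let $G$ be the component of index $n$ of $F-F^\tau$, or of $F$, respectively. Lift each $\beta(X_P)$ to $K$. By Proposition \ref{p:F}, \eqref{e:comp} and Step 2, the function
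\[G-\beta(X_P)\bar F^{\,p^n}\]
has its Laurent coefficients at $P$ in $I$. This property of a regular function on $E\setminus E[2]$ is independent of the $2$-torsion point at which it is tested. Subtracting the cases $P\neq0$ and $P=0$ gives $\beta(X_P)=2\beta(E)$ in $K/I$. Exchanging the roles of $E$ and $X_P$ gives $\beta(E)=4\beta(E)$. As $p\neq3$, we conclude that $\beta(E)=0$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{main}}\label{ss:end}
Let $V$ again be the original algebra. Then $c=16h$ is an even integer, and we fix a root $q^{1/24}\in K$. Propositions \ref{p:modp} and \ref{p:witt} hold for $V^{\otimes N}$, where $24\mid N$ and $p\nmid N$. The function $\Phi$ of $V^{\otimes N}$ takes the value $\prod\Phi(v_i)$ on $v_1\otimes\dots\otimes v_N$. In particular, Proposition \ref{p:modp}(I) holds for $V$ on $\Tate(q)$.

\emph{Part (a).} Put $f=\eta^cZ[v]\in k[\![q]\!]$, and assume $f\neq0$. Here $Z[v]$ is the value of $\phi$ on the state written as $v$ in the Weierstrass coordinate attached to $\omega=dx/x$. Replacing $\omega$ by $\lambda\omega$ multiplies this state by $\lambda^{-n}$. For $\lambda^2=E_6/E_4$, the Weierstrass model is defined over $k(j)$. So $Z[v]^N(E_4/E_6)^{Nn/2}$ is fixed by every $\tau$, and hence is purely inseparable over $k(j)$. It also lies in $k(\!(q)\!)$, which is separable over $k(j)$, so it belongs to $k(j)$. Thus $f^N$ is a meromorphic modular form of weight $N(n+c/2)$.

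The family $C_1$, restricted to $\xi_2=1$, is an \'etale cover of the moduli stack of elliptic curves. Over the local ring at a closed point, the class of $v$ in $M_1$ is $\mu e$, where $e$ is a generator and $\mu$ is regular. Choose $\oo$ dominating this local ring. Then $\|\phi(e)\|=1$, so $f^N$ has order $N\operatorname{ord}\mu\geq0$ at the point. Its order at the cusp is also a nonnegative multiple of $N$.

Every homogeneous element of $k[E_4,E_6]$ is a product of forms that each have one simple zero on the compactified stack. Hence $f^N$ is the $N$th power of a modular form, and $f$ is a modular form of weight $n+c/2$. Taking $v=\bone$ shows that $c/2$ is even and nonnegative.

\emph{Part (b).} Put $\gamma_2=E_4/\eta^8$, $\gamma_3=E_6/\eta^{12}$ and $\gamma=E_{p-1}/\eta^{2p-2}$. Let $\Lambda$ be the $p$-adic completion of $W(k)(\!(q^{1/6})\!)$. Let $\cA\subset\Lambda$ be the completion of $W(k)[\gamma_2,\gamma_3,\gamma^{-1}]$. Then $A=\cA/p$ is the coordinate ring of the ordinary locus on the smooth curve $\gamma_3^2=\gamma_2^3-1728$.

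The ring $\cA$ contains $g/\eta^{2\kappa}$ for every integral Serre form $g$ of even weight $\kappa$. By \cite[Th\'eor\`eme 10]{Se2}, modular forms on $\Gamma_0(p)$ are Serre forms. This applies to $E_4(q^p)$, $E_6(q^p)$ and $(\eta^p/\eta(q^p))^2$. So $\cA$ is stable under the Frobenius lift $q\mapsto q^p$. By the Dieudonn\'e--Cartier lemma, the embedding $\Lambda\to W(K)$ given by $q^{1/6}\mapsto[q^{1/6}]$ takes $\cA$ into $W(A)$.

Regard $\chi$ as an element of $W(K)$. By (a), its $0$th component is a nonzero element of $A$. If $\tau$ fixes $A$, it fixes this component, and it fixes $\chi^N$ by Proposition \ref{p:witt}. As $p\nmid N$, it fixes $\chi$.

Next let $\oo\supset A$ be a valuation ring of $K$, so that the reduction is ordinary. Choose an integral state $v_0$ with $\|\phi(v_0)\|=1$. Then $\Phi(v_0)^N\in W(\oo)^\times$, and Hensel's lemma gives $\Phi(v_0)\in W(\oo)^\times$. Since $\chi\,\Phi(v_0)^{N-1}\in W(\oo)$, we get $\chi\in W(\oo)$. As $A$ is normal, these two facts show that $\chi\in W(A^{\mathrm{perf}})$.

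We claim that $\Lambda\cap W(A^{\mathrm{perf}})=\cA$. The fraction field of $A$ contains a uniformizer of $k(\!(q^{1/6})\!)$, so $k(\!(q^{1/6})\!)\cap A^{\mathrm{perf}}=A$. Given an element of the intersection, subtract an element of $\cA$ with the same residue, divide by $p$, and repeat. This proves the claim, so $\chi\in\cA$.

Modulo $p^n$ we may therefore write $\chi$ as $\gamma^{-m}$ times a polynomial in $\gamma_2$ and $\gamma_3$, with $p^n\mid m$. Retain only the monomials contributing exponents of $q$ in $-c/24+\ZZ$. As $E_{p-1}^m\equiv1\pmod{p^n}$, we find that $\eta^c\chi$ is congruent to a weakly holomorphic form over $W(k)$ of weight $c/2+m(p-1)$. Expand this form in the basis $E_4^aE_6^b\Delta^r$ with $b\in\{0,1\}$, which is unitriangular over $\ZZ$ with respect to $q$-expansions. Since $\eta^c\chi\in\ZZ[\![q]\!]$, the coefficients with $r<0$ vanish modulo $p^n$, and the others are congruent to integers. So the form may be taken holomorphic with integer coefficients. This proves Theorem \ref{main}. \qed

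\begin{rmk}\label{r:unique}
The integer $c$ is the only one for which the reduction of $q^{-c/24}\sum(\dim V_n)q^n$ is algebraic over $k(j)$. Indeed, $q$ is transcendental over $k(j)$ by a theorem of Voloch \cite{Vol}.
\end{rmk}

\section{The Heisenberg algebra}\label{s:heis}
Let $k[\alpha_{-1},\alpha_{-2},\dots]$ be the rank one Heisenberg algebra over $k$. It is obtained by reducing the unit ball of the $p$-adic Heisenberg algebra of \cite{FM}. Its simple quotient, studied by Li and Mu \cite{LM}, is
\[L=k[\alpha_{-1},\alpha_{-2},\dots]/(\alpha_{-pn},\ \alpha_{-n}^p:n\geq1).\]

\begin{prop}
The algebra $L$ is holomorphic, with
\[c=(p-1)^2,\qquad\chi=\frac{\eta(q^p)^2}{\eta(q)\,\eta(q^{p^2})}.\]
\end{prop}
\begin{proof}
Before passing to the quotient, the coordinate action and the invariant form are defined over $\ZZ$. They satisfy the identities in Definition \ref{d:hol} because these hold over $\mathbf Q$. The monomials $\prod\alpha_{-n}^{m_n}$ are orthogonal, with norms $\pm\prod n^{m_n}m_n!$. So the ideal above is the radical of the form.

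Put $\alpha(f)=\Res_tf(t)Y(\alpha_{-1}\bone,t)$. The ideal is generated by the central operators $\alpha(f)^p$, together with the operators $\alpha(f)$ for $f$ a series in $t^p$. Coordinate changes act by substitution in $f$, so they preserve it. This gives axioms (1) and (2).

The $C_2$-quotient is spanned by the powers $\alpha_{-1}^i$ with $i<p$, which gives axiom (3). Since $(\alpha_{-m}+\alpha_{1-m})b\in O(L)$ for $m\geq2$, each $\alpha_{-m}b$ is congruent to $\pm\alpha_{-p}b=0$. This gives axiom (4).

The graded dimension is $\prod_{p\nmid n}(1-q^{pn})/(1-q^n)$. After multiplication by $q^{-(p-1)^2/24}$ it is the stated eta quotient. Modulo $p$ this equals $\eta^{-(p-1)^2}=\gamma^{(p-1)/2}$, which is algebraic over $k(j)$. Now apply Remark \ref{r:unique}.
\end{proof}

The form in Theorem \ref{main}(a) for $v=\bone$ is here the $(p-1)/2$th power of the Hasse invariant. The Virasoro central charge $1\in k$ has been refined to the integer $(p-1)^2$. For $p=7$ we get $c=36$, so the divisibility of $c$ by $8$, familiar over $\mathbf C$, can fail. Finally, $\eta^c\chi$ has no zero in the upper half plane or at $q=0$, so it is not a classical form of level one. Thus $p$-adic modular forms cannot be removed from Theorem \ref{main}(b), and $L$ is not the reduction of a holomorphic algebra to which Zhu's theorem applies.

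\begin{rmk}
For $p\geq5$, the Hauptmoduln that occur as graded dimensions in modular moonshine \cite{Ryba,BR} have the shape predicted by Theorem \ref{main}, with $c=24$. We have not verified Definition \ref{d:hol} for those algebras.
\end{rmk}

\begin{rmk}
Our argument excludes $p=2$ and $p=3$, and it does not treat rational algebras with more than one simple module. We also do not know whether $\eta^c\chi$ is always overconvergent, or even classical of some level $p^n$, as it is for $L$.
\end{rmk}

\end{document}
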